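\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}
\newtheorem*{defi}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}

\title{Countably categorical projective planes have the independence property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Hrushovski constructed a stable $\omega$-categorical pseudoplane in 1988, and it has remained open whether a projective plane can have the same two properties. We prove that it cannot. In fact, every $\omega$-categorical projective plane or thick generalised polygon has the $k$-independence property for all $k$. The same conclusion holds for pseudofinite planes and polygons.
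\end{abstract}

\section{Introduction}

Geometric stability theory took much of its early shape from a question about points and lines. A \emph{pseudoplane} is an incidence structure in which every line has infinitely many points, two distinct lines share only finitely many points, and the dual conditions hold. Lachlan~\cite{Lachlan} conjectured that no pseudoplane is $\omega$-categorical, and showed that this would force all stable $\omega$-categorical theories to be $\omega$-stable. Zilber~\cite{Zilber} confirmed the conjecture for totally categorical structures, and Cherlin, Harrington and Lachlan~\cite{CHL} did so for $\omega$-stable ones. It was then refuted by Hrushovski~\cite{HrushovskiPseudoplane}, whose counterexample is stable.

The most familiar pseudoplanes are the infinite projective planes. Variants of Hrushovski's construction produce stable projective planes~\cite{Baldwin} and generalised polygons~\cite{Tent}, and the free planes and polygons are stable too~\cite{HP, AT}. None of these examples is $\omega$-categorical. Whether an $\omega$-categorical projective plane exists has remained open, with or without the requirement of stability; see~\cite{Ikeda} and the references there. Apart from the $\omega$-stable case, the closest earlier result known to us is due to Ikeda~\cite{Ikeda}, who showed that Hrushovski's method cannot produce such a plane.

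We identify an incidence structure with its incidence graph. For $n\geq3$, a \emph{generalised $n$-gon} is a bipartite graph of diameter $n$ and girth $2n$ in which all degrees are at least $3$. Thus our polygons are always thick, and the generalised $3$-gons are exactly the projective planes. An infinite structure in a countable language is \emph{$\omega$-categorical} if its theory has a unique countable model up to isomorphism. We will use this property through the following classical facts.

\begin{lemma}[Ryll-Nardzewski; see Section 7.3 of \cite{Hodges}]\label{lemma:RN}
Let $M$ be $\omega$-categorical. For every finite $A\subseteq M$ and every $m$, only finitely many subsets of $M^m$ are definable over $A$. Every infinite graph interpretable in $M$ with parameters is $\omega$-categorical.
\end{lemma}

Our obstruction to stability lies in Shelah's hierarchy of higher independence properties~\cite{Shelah, CPT}.

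\begin{defi}[$k$-independence]
A relation $R(x;y_1,\dots,y_k)$ \emph{shatters an $N$-box} if there are $b_i^j$, for $i\in[k]$ and $j\in[N]$, and $a_I$, for $I\subseteq[N]^k$, such that
\[
R\big(a_I;b_1^{j_1},\dots,b_k^{j_k}\big)\iff(j_1,\dots,j_k)\in I.
\]
A structure has the \emph{$k$-independence property} if some formula, whose variables $x,y_1,\dots,y_k$ may be tuples, shatters an $N$-box for every $N$. Otherwise it is \emph{$k$-dependent}.
\end{defi}

Allowing parameters in the formula makes no difference, as they can be absorbed into $x$. The $1$-dependent structures are also called NIP. Every stable structure is NIP, and every $k$-dependent structure is $(k+1)$-dependent. We settle the existence question negatively at all of these levels.

\begin{theorem}\label{thm:main}
Every $\omega$-categorical generalised polygon has the $k$-independence property for all $k\geq1$. Consequently, no stable, NIP or $k$-dependent $\omega$-categorical structure interprets an infinite projective plane.
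\end{theorem}

The proof takes place in finite polygons, and it yields a second theorem. An infinite structure is \emph{pseudofinite} if every sentence true in it has a finite model.

\begin{theorem}\label{thm:pseudofinite}
Every pseudofinite generalised polygon has the $k$-independence property for all $k\geq1$. In particular, no pseudofinite projective plane is stable.
\end{theorem}

For planes over fields, Theorem~\ref{thm:pseudofinite} follows from work of Duret~\cite{Duret} when $k=1$, and of Beyarslan~\cite{Beyarslan} and Hempel~\cite{Hempel} in general. Their arguments rely on rational points of varieties, which have no counterpart in an arbitrary finite plane. We use only counting, and no notion of rank is needed. The idea of comparing moments of intersection numbers has a precedent in Hrushovski's work on unimodular minimal structures~\cite{HrushovskiUnimodular}.

Having many finite subplanes is not by itself enough for either conclusion: the plane over $\overline{\mathbb{F}}_p$ is a union of finite planes and is $\omega$-stable. We also stress that Theorem~\ref{thm:main} leaves open the existence of an $\omega$-categorical plane with no tameness assumption at all. We return to this in Section~\ref{section:discussion}.

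\section{Preliminaries}\label{section:preliminaries}

From now on $n\geq3$ is fixed, $\Gamma$ is a generalised $n$-gon, and $\Gamma(v)$ is the set of neighbours of a vertex $v$. Since the girth is $2n$, a non-backtracking walk of length at most $n$ is a shortest path. For the same reason, two vertices at distance less than $n$ are joined by a unique shortest path, their \emph{geodesic}.

Two vertices $v,w$ at distance $n$ are \emph{opposite}. Each $y\in\Gamma(v)$ is then at distance $n-1$ from $w$, so exactly one $y'\in\Gamma(w)$ is at distance $n-2$ from $y$. The map $y\mapsto y'$ is the \emph{projection} from $v$ to $w$. It is a bijection $\Gamma(v)\to\Gamma(w)$, whose inverse is the projection from $w$ to $v$.

We first set up coordinates, in a simplified form of the usual coordinatisation~\cite[Chapter 3]{VM}.

\begin{defi}[Frame]
A \emph{frame} in $\Gamma$ consists of a cycle $w_0,w_1,\dots,w_{2n-1}$ and vertices $o_0,\dots,o_{2n-3}$ such that $o_i$ is opposite both $w_i$ and $w_{i+2}$. Given a frame, we put
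\[
S=\Gamma(w_0)\setminus\{w_1\},\qquad T=\Gamma(w_1)\setminus\{w_0\}.
\]
A vertex has \emph{type} $\varepsilon\in\{0,1\}$ if it lies in the same class of the bipartition as $w_\varepsilon$.
\end{defi}

Frames exist: take for $o_i$ the end of a path of length $n-1$ from $w_{i+1}$ whose first step avoids $w_i$ and $w_{i+2}$.

Fix a frame and a vertex $v$ of type $\varepsilon$. If $w_i$ is a vertex of the cycle farthest from $v$, then both of its neighbours on the cycle are closer to $v$. There are thus two shortest paths from $v$ to $w_i$, and these vertices are opposite. Let $i$ be the least index with $w_i$ opposite $v$, and let $j\equiv i+n \pmod{2n}$ with $0\leq j<2n$. Then $w_j$ has type $\varepsilon$, and composing the projections along
\[
v,\ w_i,\ w_j,\ o_{j-2},\ w_{j-2},\ o_{j-4},\ \dots,\ w_\varepsilon
\]
gives a bijection $\rho_v:\Gamma(v)\to\Gamma(w_\varepsilon)$. In particular, the degree of a vertex depends only on its type.

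For $u\in\Gamma(v)$, follow $\rho_v$ by the permutation that exchanges $\rho_v(u)$ with $w_{1-\varepsilon}$ and fixes everything else. This gives a bijection $\lambda_{u,v}$ from $\Gamma(v)\setminus\{u\}$ onto $S$ if $\varepsilon=0$, and onto $T$ if $\varepsilon=1$. We call its values \emph{labels}.

A \emph{shape} is a formal finite product of copies of $S$ and $T$. A shape $D$ gives a set $D(\Gamma)$ in every framed $n$-gon, and we omit $\Gamma$ when it is clear. The labels $\lambda_{v_{i-1},v_i}(v_{i+1})$, for $1\leq i\leq n-2$, identify the paths
\[
v_0=w_0,\quad v_1=w_1,\quad v_2,\ \dots,\ v_{n-1}
\]
with the elements of the shape $A=T\times S\times T\times\cdots$ with $n-2$ factors.

Consider the path given by $a\in A$. Its end $v_{n-1}$ is opposite every $x\in S$, and the projection from $v_{n-1}$ to $x$ sends $v_{n-2}$ to $w_0$. Following this projection by $\lambda_{w_0,x}$, we get a bijection
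\[
\pi_{a,x}:\Gamma(v_{n-1})\setminus\{v_{n-2}\}\to T.
\]
Note that $w_{2n-1}\in S$, and define
\[
H:A\times S\times T\to T,\qquad H(a,x,b)=\pi_{a,x}\big(\pi_{a,w_{2n-1}}^{-1}(b)\big).
\]
Exchanging $w_0$ with $w_1$ and using $w_2$ in place of $w_{2n-1}$, we obtain in the same way a shape $A^*$ and an operation $H^*:A^*\times T\times S\to S$.

\begin{remark}
In a projective plane, think of $w_1$ as the line at infinity and of $S$ as the set of vertical lines. Then $H(a,x,b)$ records where the line with slope $a$ and intercept $b$ meets the vertical line $x$. Up to the choice of labels, this is Hall's ternary operation~\cite{Hall}, which over a field is $ax+b$.
\end{remark}

\begin{defi}[Term map]
A \emph{term map} from one shape to another is a map each of whose coordinates is given by a fixed expression built from the input variables, $H$ and $H^*$.
\end{defi}

A term map can be evaluated in every framed $n$-gon. The construction above uses only distances and geodesics, a bounded number of times. Hence each term map is defined over the frame by a first-order formula that does not depend on $\Gamma$.

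Call a set of vertices \emph{closed} if it contains the frame and the geodesic between any two of its vertices that are not opposite.

\begin{lemma}\label{lemma:closed}
A closed set induces a generalised $n$-gon $\Gamma'$ with the same frame. Every term map of $\Gamma'$ is the restriction of the corresponding term map of $\Gamma$.
\end{lemma}

\begin{proof}
Distances smaller than $n$ are realised inside $\Gamma'$ by definition. Every $u\in\Gamma'$ has a neighbour $u'\in\Gamma'$, because $u$ is not opposite both $w_0$ and $w_1$. If $v\in\Gamma'$ is opposite $u$, then the geodesic from $u'$ to $v$ lies in $\Gamma'$, so the distance $n$ is realised as well. Thus $\Gamma'$ has the same distances as $\Gamma$. As it contains the frame, it has diameter $n$ and girth $2n$.

It follows that the projections of $\Gamma'$, and hence its maps $\rho_v$ and its labels, are restrictions of those of $\Gamma$. In particular, degrees in $\Gamma'$ depend only on type. For $i=0,1$, the geodesic from $w_{i+1}$ to $o_i$ provides a neighbour of $w_{i+1}$ other than $w_i$ and $w_{i+2}$. So all degrees in $\Gamma'$ are at least $3$. Finally, $H$ and $H^*$ restrict to $\Gamma'$ because the projections and labels do.
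\end{proof}

We now turn to finite framed $n$-gons, for which we write $s=|S|$ and $t=|T|$.

\begin{lemma}[Feit--Higman, D.~G.~Higman, Haemers--Roos; see Section 1.7 of \cite{VM}]\label{lemma:orders}
In a finite generalised $n$-gon we have $n\in\{3,4,6,8\}$, $s\leq t^3$ and $t\leq s^3$.
\end{lemma}

For planes this is elementary, since $s=t$. The lemma shows that $s$ tends to infinity with the number of vertices. Constants in $O(\cdot)$ may depend on $n$ and on the term maps involved, but never on the polygon or on elements of it. Random elements are uniform and independent unless stated otherwise, and $\mu$ is the uniform probability measure on a shape.

\begin{lemma}\label{lemma:H}
In a finite framed $n$-gon, the following statements and their analogues for $H^*$ hold.
\begin{enumerate}[(a)]
\item For all $a\in A$ and $x\in S$, the map $b\mapsto H(a,x,b)$ is a permutation of $T$.
\item For distinct $x,x'\in S$ and random $(a,b)\in A\times T$, the pair $\big(H(a,x,b),H(a,x',b)\big)$ is uniform on $T^2$.
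\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate from the definition.

For (b), let $O$ be the set of vertices opposite $w_0$. For each $y\in\Gamma(w_0)$, taking the endpoint is a bijection from the paths of length $n$ that begin with $w_0,y$ onto $O$. The case $y=w_1$ shows that $v=\pi_{a,w_{2n-1}}^{-1}(b)$ is uniform on $O$. We have
\[
H(a,x,b)=\lambda_{w_0,x}(z),\qquad H(a,x',b)=\lambda_{w_0,x'}(z'),
\]
where $z$ and $z'$ are the neighbours of $x$ and $x'$ on their geodesics to $v$.

By the case $y=x$, we may instead generate $v$ as the end of a random path $z_0=w_0,\ z_1=x,\ z_2,\dots,z_n=v$, chosen one step at a time. Here $z=z_2$ is uniform on $\Gamma(x)\setminus\{w_0\}$. Condition on $z_2,\dots,z_{n-1}$. Then $v$ is uniform on $\Gamma(z_{n-1})\setminus\{z_{n-2}\}$. The vertex $z_{n-1}$ is opposite $x'$, and the projection to $x'$ sends $z_{n-2}$ to $w_0$ and $v$ to $z'$. Therefore $z'$ is conditionally uniform on $\Gamma(x')\setminus\{w_0\}$.
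\end{proof}

Part (b) says that $H$ is a strongly universal family in the sense of Wegman and Carter~\cite{WC}. We need such families with other domains and ranges, and can afford a small error. Call a random element of a shape \emph{nearly uniform} if its distribution is within total variation distance $O(s^{-8})$ of the uniform one.

\begin{defi}[Hash]
Let $K$ and $D$ be shapes. A term map $h:K\times S^\ell\to D$, written $h_\kappa(x)$, is a \emph{hash} if for all distinct $x,x'\in S^\ell$ and a random \emph{key} $\kappa\in K$, the pair $\big(h_\kappa(x),h_\kappa(x')\big)$ is nearly uniform on $D^2$.
\end{defi}

\begin{lemma}\label{lemma:hash}
For every $\ell\geq1$ and every shape $D$, there are a shape $K$ and a hash $K\times S^\ell\to D$.
\end{lemma}

\begin{proof}
Using independent keys for the coordinates of $D$, it suffices to treat two cases.

\textbf{Case 1: $D=T$.} Take the key $(a_1,\dots,a_\ell,b_0)\in A^\ell\times T$. On input $x$, put $b_j=H(a_j,x_j,b_{j-1})$ for $j\in[\ell]$ and output $b_\ell$. Let $b'_j$ be the corresponding values for $x'\neq x$, and let $i$ be the first index with $x_i\neq x'_i$. By Lemma~\ref{lemma:H}(a), the value $b_{i-1}=b'_{i-1}$ is uniform, and it is independent of $a_i$. By Lemma~\ref{lemma:H}(b), the pair $(b_i,b'_i)$ is uniform on $T^2$. For fixed $a_{i+1},\dots,a_\ell$, each later step applies a permutation to each entry of this pair. So $(b_\ell,b'_\ell)$ is exactly uniform.

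\textbf{Case 2: $D=S$.} Use $24$ independent copies of the hash from Case 1 to map $S^\ell$ to $T^{24}$. Two distinct inputs have the same image with probability $t^{-24}$, which is at most $s^{-8}$ by Lemma~\ref{lemma:orders}. Then map $T^{24}$ to $S$ by the construction of Case 1 applied to $H^*$, with a fresh key. Whenever the two intermediate images differ, the pair of outputs is uniform on $S^2$.
\end{proof}

Our last tool is the standard box norm inequality, which follows from $k+1$ applications of the Cauchy--Schwarz inequality.

\begin{lemma}[\cite{BNS, Gowers}]\label{lemma:box}
Let $X_0,\dots,X_k$ be non-empty finite sets and let $f,u_0,\dots,u_k:X_0\times\dots\times X_k\to[-1,1]$, where $u_i$ does not depend on the coordinate in $X_i$. Then $|\E\, fu_0\cdots u_k|\leq\|f\|_\square$, where
\[
\|f\|_\square^{2^{k+1}}=\E\prod_{\omega\in\{0,1\}^{k+1}}f\big(x_0^{\omega_0},\dots,x_k^{\omega_k}\big)
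\]
and $x_i^0,x_i^1$ are random elements of $X_i$.
\end{lemma}

We can now state the finite result behind both theorems of the introduction. Here $F^e$ denotes the $e$-th iterate of $F$.

\begin{theorem}\label{thm:finite}
There are a shape $D$ and a term map $F:D\to D$ with the following property. For every $k\geq1$ there are a shape $K$ and a term map $\phi:K\times S^k\to D$ such that, for all $e,N\geq1$, the relation
\[
\phi(\kappa;x_1,\dots,x_k)\in F^e(D)
\]
shatters an $N$-box in every finite framed $n$-gon that is sufficiently large in terms of $k$, $e$ and $N$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Gamma$ be an $\omega$-categorical generalised $n$-gon, fix a frame and $k$, and take $F$ and $\phi$ from Theorem~\ref{thm:finite}. The iterates of $F$ on $D(\Gamma)$ are all definable over the frame, so by Lemma~\ref{lemma:RN} they form a finite semigroup. Hence $F^{2e}=F^e$ for some $e\geq1$. Let
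\[
U=\{z\in D(\Gamma):F^e(z)=z\}.
\]
We show that the definable relation $\phi(\kappa;x_1,\dots,x_k)\in U$ shatters an $N$-box for every $N$.

The definable closure of a finite set containing the frame is finite by Lemma~\ref{lemma:RN}, and it is closed because geodesics are unique. So $\Gamma$ has arbitrarily large finite closed subsets $\Gamma'$. By Lemma~\ref{lemma:closed}, each is a framed $n$-gon to which $F$ and $\phi$ restrict. Since $F^e$ is idempotent,
\[
U\cap D(\Gamma')=F^e\big(D(\Gamma')\big).
\]
On tuples from $\Gamma'$, our relation therefore coincides with the relation of Theorem~\ref{thm:finite} computed in $\Gamma'$. It shatters an $N$-box once $\Gamma'$ is large enough.

Finally, suppose that an $\omega$-categorical structure $M$ interprets an infinite projective plane. That plane is $\omega$-categorical by Lemma~\ref{lemma:RN}, and translating the formula above through the interpretation shows that $M$ has the $k$-independence property for every $k$.
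\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pseudofinite}]
Fix $k$. Let $\psi$ be a formula which expresses $\phi(\kappa;x_1,\dots,x_k)\in F(D)$ in all framed $n$-gons, with the frame included in the first tuple of variables. Suppose that $\psi$ shatters no $N$-box in some pseudofinite generalised $n$-gon. For each $m$, a single sentence says that a graph is a generalised $n$-gon with at least $m$ vertices in which $\psi$ shatters no $N$-box. All these sentences have finite models, contradicting Theorem~\ref{thm:finite} with $e=1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:finite}}

We need $F$ to miss a positive proportion of $D$, without ever compressing a dense set into a sparse one. Over a finite field, $x\mapsto x^2+x$ behaves in this way. The main point is that one fixed expression does so in every large finite polygon.

\begin{proposition}\label{prop:map}
There are a shape $D$ and a term map $F:D\to D$ such that, in every sufficiently large finite framed $n$-gon,
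\begin{enumerate}[(a)]
\item $\mu(F(D))\leq3/4$;
\item $\mu(F(V))\geq\mu(V)^2/3$ for every $V\subseteq D$.
\end{enumerate}
\end{proposition}

The other ingredient turns any set of intermediate density into a relation that shatters large boxes.

\begin{proposition}\label{prop:shatter}
For every shape $D$ and every $k\geq1$, there are a shape $K$ and a term map $\phi:K\times S^k\to D$ with the following property. Let $\delta>0$ and $N\geq1$. In every sufficiently large finite framed $n$-gon, and for every $U\subseteq D$ with $\delta\leq\mu(U)\leq1-\delta$, the relation $\phi(\kappa;x_1,\dots,x_k)\in U$ shatters an $N$-box.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Take $D$ and $F$ from Proposition~\ref{prop:map}, and $\phi$ from Proposition~\ref{prop:shatter}. Applying Proposition~\ref{prop:map}(b) $e$ times, and using $F^e(D)\subseteq F(D)$, we obtain
\[
3^{1-2^e}\leq\mu\big(F^e(D)\big)\leq\frac34.
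\]
So Proposition~\ref{prop:shatter} applies to $U=F^e(D)$ with $\delta=3^{-2^e}$.
\end{proof}

We prove Proposition~\ref{prop:shatter} first. The map $\phi$ will imitate a multilinear polynomial in $x_1,\dots,x_k$ with coefficient vector $\kappa$.

\begin{proof}[Proof of Proposition~\ref{prop:shatter}]
Put $K_0=D$, and use Lemma~\ref{lemma:hash} to choose successively hashes $h^i:K_i\times S\to K_{i-1}$ for $i\in[k]$. Define term maps $\phi^i:K_i\times S^i\to D$ by $\phi^0(\kappa)=\kappa$ and
\[
\phi^i(\kappa;x_1,\dots,x_i)=\phi^{i-1}\big(h^i_\kappa(x_i);x_1,\dots,x_{i-1}\big).
\]
Let $K=K_k$ and $\phi=\phi^k$.

Suppose that $x_j^0\neq x_j^1$ for all $j\leq i$. We claim that for random $\kappa\in K_i$, the tuple
\[
\big(\phi^i(\kappa;x_1^{\omega_1},\dots,x_i^{\omega_i})\big)_{\omega\in\{0,1\}^i}
\]
is nearly uniform on $D^{2^i}$. This is clear for $i=0$. For $i\geq1$, we may replace $h^i_\kappa(x_i^0)$ and $h^i_\kappa(x_i^1)$ by two independent random elements of $K_{i-1}$, at a cost of $O(s^{-8})$ in total variation. The two halves of the tuple then become independent, and each is nearly uniform by induction.

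Let $\alpha=\mu(U)$, and define $f=\one[\phi\in U]-\alpha$ on $K\times S\times\dots\times S$. We have
\[
\|f\|_\square^{2^{k+1}}
=\E_{x_1^0,x_1^1,\dots,x_k^0,x_k^1}\Bigg(\E_\kappa\prod_{\omega\in\{0,1\}^k}f\big(\kappa,x_1^{\omega_1},\dots,x_k^{\omega_k}\big)\Bigg)^2.
\]
By the claim, the inner expectation is $O(s^{-8})$ unless $x_j^0=x_j^1$ for some $j$, and this happens with probability at most $k/s$. Thus $\|f\|_\square\to0$ as $s\to\infty$, uniformly in $U$.

Now choose random $y_i^j\in S$ for $i\in[k]$ and $j\in[N]$, and random $\kappa_I\in K$ for $I\subseteq[N]^k$. A \emph{cell} is a tuple $c=(I,j_1,\dots,j_k)$, so there are $m=2^{N^k}N^k$ cells. Write $f_c=f(\kappa_I,y_1^{j_1},\dots,y_k^{j_k})$. The probability that our choices witness the shattering of an $N$-box is
\[
\E\Bigg[\prod_{c:\ (j_1,\dots,j_k)\in I}(\alpha+f_c)\prod_{c:\ (j_1,\dots,j_k)\notin I}(1-\alpha-f_c)\Bigg].
\]
Expand the product. The term containing no $f_c$ is at least $\delta^m$. Each other term is $\E\prod_{c\in C}f_c$, for a non-empty set $C$ of cells, times a coefficient in $[-1,1]$.

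Pick $c_0\in C$ and condition on all variables except the $k+1$ that occur in $f_{c_0}$. Every other factor omits at least one of these $k+1$ variables. Grouping the factors according to an omitted variable, Lemma~\ref{lemma:box} gives $|\E\prod_{c\in C}f_c|\leq\|f\|_\square$. The probability is therefore at least $\delta^m-2^m\|f\|_\square$, which is positive for large $s$.
\end{proof}

For Proposition~\ref{prop:map} we will take $F(\kappa,x)=(\kappa,g_\kappa(x))$, where $g$ is a hash with input and output in $S$. Not every hash works. The affine maps $x\mapsto ax+b$ of a field have as many collisions on average as a random function, but all of these come from the rare keys with $a=0$, so the resulting $F$ is almost surjective. To exclude such behaviour we must also control triple collisions.

\begin{lemma}\label{lemma:triples}
There is a hash $g:K\times S\to S$ such that, for all distinct $x_1,x_2,x_3\in S$ and all $y\in S$,
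\[
\prob_\kappa\big(g_\kappa(x_1)=g_\kappa(x_2)=g_\kappa(x_3)=y\big)=s^{-3}+O(s^{-4}).
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:map}]
With $g$ as in Lemma~\ref{lemma:triples}, let $D=K\times S$ and $F(\kappa,x)=(\kappa,g_\kappa(x))$. For random $z=(\kappa,y)\in D$, let
\[
d=|F^{-1}(z)|=|\{x\in S:g_\kappa(x)=y\}|.
\]
Then $\E d=1$, and
\begin{align*}
\E\binom d2&=\binom s2\big(s^{-2}+O(s^{-8})\big)=\frac12+O(s^{-1}),\\
\E\binom d3&=\binom s3\big(s^{-3}+O(s^{-4})\big)=\frac16+O(s^{-1}).
\end{align*}
The Bonferroni inequality $\one[d\geq1]\leq d-\binom d2+\binom d3$ gives $\mu(F(D))\leq\frac23+O(s^{-1})$, which proves (a).

For large $s$ we also have $\E d^2=2+O(s^{-1})\leq3$. Since $V\subseteq F^{-1}(F(V))$, the Cauchy--Schwarz inequality gives
\[
\mu(V)\leq\E\big(d\cdot\one[z\in F(V)]\big)\leq\sqrt{3\mu(F(V))},
\]
which proves (b).
\end{proof}

It remains to pass from pairs to triples. The idea is to let both the key and the input of one hash depend on $x$, through two further hashes. After a suitable conditioning, one of the three events will depend only on the key and another only on the input. The third can then be handled by the computation behind the leftover hash lemma~\cite{ILL}. Gowers and Viola~\cite{GV} obtained a related amplification of pairwise independence for products in groups.

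\begin{proof}[Proof of Lemma~\ref{lemma:triples}]
By Lemma~\ref{lemma:hash}, choose a hash $h:L\times S^8\to S$, and then hashes $p:K_1\times S\to L$ and $q:K_2\times S\to S^8$. Put $K=K_1\times K_2$ and
\[
g_{(\kappa_1,\kappa_2)}(x)=h_{p_{\kappa_1}(x)}\big(q_{\kappa_2}(x)\big).
\]
Fix distinct $x_1,x_2,x_3\in S$, and write $P_i=p_{\kappa_1}(x_i)$ and $Q_i=q_{\kappa_2}(x_i)$. The triples $(P_1,P_2,P_3)$ and $(Q_1,Q_2,Q_3)$ are independent of each other, and any two entries of either triple form a nearly uniform pair.

In particular, $(P_1,P_2,Q_1,Q_2)$ is nearly uniform. If it were exactly uniform, then $h_{P_1}(Q_1)$ and $h_{P_2}(Q_2)$ would be independent, and each would be nearly uniform. Hence $g$ is a hash.

Fix $y\in S$. Let $B_i$ be the event that $h_{P_i}(Q_i)=y$, and let $f=\one_{\{y\}}-1/s$, a function on $S$ with mean zero. Then
\[
\prob(B_1\cap B_2\cap B_3)=\frac1s\,\prob(B_1\cap B_2)+\Delta,
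\qquad
\Delta=\E\big[\one_{B_1}\one_{B_2}\,f(h_{P_3}(Q_3))\big].
\]
The first summand is $s^{-3}+O(s^{-9})$, so it suffices to show that $\Delta=O(s^{-4})$.

Condition on $W=(P_1,P_3,Q_2,Q_3)$. Given $W$, the variables $P_2$ and $Q_1$ are independent. The conditional law of $P_2$ depends only on $(P_1,P_3)$, and that of $Q_1$ only on $(Q_2,Q_3)$. Thus $B_1$ and $B_2$ are conditionally independent, and
\[
\prob(B_2\mid W)=u(P_1,Q_2,P_3),\qquad \prob(B_1\mid W)=v(P_1,Q_2,Q_3)
\]
for some functions $u,v$ with values in $[0,1]$. We set them equal to zero on arguments of probability zero. It follows that
\[
\Delta=\E\big[u(P_1,Q_2,P_3)\,v(P_1,Q_2,Q_3)\,f(h_{P_3}(Q_3))\big].
\]

The integrand is a function of $W$ bounded by $1$ in absolute value, and $W$ is nearly uniform. At a cost of $O(s^{-8})$, we may therefore take $W$ to be exactly uniform. Fix $P_1$ and $Q_2$, and drop them from the notation. For random $P\in L$ and $Q,Q'\in S^8$, the Cauchy--Schwarz inequality gives
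\begin{align*}
\Big|\E_{P,Q}\,u(P)v(Q)f(h_P(Q))\Big|^2
&\leq\E_P\Big(\E_Q\,v(Q)f(h_P(Q))\Big)^2\\
&\leq\E_{Q,Q'}\Big|\E_P\,f(h_P(Q))f(h_P(Q'))\Big|.
\end{align*}
When $Q\neq Q'$, the inner expectation is $O(s^{-8})$, because $h$ is a hash and $f$ has mean zero. The event $Q=Q'$ has probability $s^{-8}$. So the right-hand side is $O(s^{-8})$, uniformly in $P_1$ and $Q_2$, and $\Delta=O(s^{-4})$ as required.
\end{proof}

\section{Discussion and open problems}\label{section:discussion}

We used $\omega$-categoricity in only two places: to find large finite subpolygons, and to make some iterate of $F$ idempotent. The idempotent matters because its image is its set of fixed points. Membership in that set is the same in a finite subpolygon as in the whole structure, which need not be true of the image of $F$ itself.

Theorem~\ref{thm:main} shows that an $\omega$-categorical plane would have to define random-like relations of every arity. Some $\omega$-categorical structures do this, so the unrestricted problem is still open.

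\begin{question}\label{quest:existence}
Is there an $\omega$-categorical projective plane? Is there one whose theory is simple?
\end{question}

The iterated images of a random function have densities tending to zero. Our estimates do not show this for $F$, because all of its iterates reuse a single key.

\begin{question}\label{quest:iterates}
For $n=3$, is there a term map $F:D\to D$ that satisfies Proposition~\ref{prop:map}(b) and has the following property? For every $\delta>0$ there is $j$ such that $\mu(F^j(D))<\delta$ in all sufficiently large finite framed planes.
\end{question}

Such a map would answer Question~\ref{quest:existence} negatively. Indeed, if $F^e$ is idempotent, then every $F^j(D)$ contains $F^e(D)$, whose density is at least $3^{1-2^e}$.

Since the subplane generated by $r$ points of an $\omega$-categorical plane has bounded size, a positive answer to the following purely finite question would also be enough.

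\begin{question}
Is there an absolute constant $r$ such that, for every $m$, every sufficiently large finite projective plane contains $r$ points that generate a subplane of order at least $m$?
\end{question}

\end{document}
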